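\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\E{\mathbf E}
\def\P{\mathbf P}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Tr{\operatorname{Tr}}
\def\Re{\operatorname{Re}}
\def\End{\operatorname{End}}
\def\dif{\mathrm d}
\def\cE{\mathcal E}
\def\cT{\mathcal T}
\def\cC{\mathcal C}
\def\1{\mathbf 1}

\begin{document}

\title{Deconfinement for lattice Yang--Mills--Higgs in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that lattice Yang--Mills--Higgs theory with the Wilson action has a deconfined phase in dimension $d\ge4$ whenever the Higgs field breaks the structure group to an abelian subgroup. In particular, the four-dimensional $SU(N)$ model with an adjoint Higgs field passes from area law to perimeter law as $\beta$ increases. If the unbroken group has a $U(1)$ factor and the Higgs coupling is large, we also show that there is no mass gap at weak coupling; this covers the lattice electroweak model. The main tool is a form of Gaussian domination for nonlinear observables, which replaces the duality used in the abelian theory.
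\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The purpose of this article is to prove that a non-abelian lattice Yang--Mills--Higgs model in four dimensions has a transition between area law and perimeter law. For $SU(2)$ with an adjoint Higgs field, this is the transition from the confined phase to the Coulomb phase of the Georgi--Glashow model \cite{GG72}.

Wilson \cite{Wil74} proposed the decay of large loops as a test for confinement. Osterwalder and Seiler \cite{OS78} proved the area law at strong coupling; see \cite{DF80,CNS25} for extensions. Results in the opposite direction are fewer. For $U(1)$ in four dimensions, deconfinement at weak coupling is due to Guth \cite{Gut80} and Fr\"ohlich--Spencer \cite{FS82}, who also proved that this phase is massless. See \cite{GS23} for finer estimates and \cite{KK86} for the non-compact abelian Higgs model. Finite groups are treated in \cite{Cao20,FLV23}. For $SU(N)$, Borgs and Seiler \cite{BS83} proved deconfinement at high temperature, where $\beta$ has to grow with the temporal size of the lattice.

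A Higgs field which breaks the gauge symmetry completely leads to a massive theory \cite{OS78,FrS79}. This case has been studied recently in \cite{Cha24,CY25,RYZ26}. See also \cite{SZZ24} for mass gaps obtained from the Langevin dynamic and \cite{BCHZ26} for the continuum theory in two dimensions. Shen, Smith and Zhu \cite{SSZ25} derived the Makeenko--Migdal equations of the lattice model. They asked whether it has transitions between area law and perimeter law, and they pointed to Higgs fields in other representations, such as the adjoint, as a natural generalization.

An adjoint Higgs field leaves a subgroup unbroken, generically a torus. At infinite Higgs coupling the model is then abelian, and its Coulomb phase has long been expected to survive at finite coupling \cite{FrS79,BKSLN82}. We know of no earlier proof. The abelian arguments need a dual measure with positive weights, and the charged components of the gauge field destroy this positivity. We give a proof which does not use duality.

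We now describe the model. Let $G\subset U(N)$ be a compact connected Lie group acting orthogonally on a finite-dimensional real vector space. Fix a vector $\varphi_0$, with orbit $M=G\varphi_0$ and stabilizer $H$. A configuration consists of $Q_e\in G$ for the oriented edges, with $Q_{e^{-1}}=Q_e^{-1}$, and $\Phi_x\in M$ for the vertices. The action is
\begin{equation}\label{e:action}
\mathcal S(Q,\Phi)=\beta\sum_p\Re\Tr Q_p+\kappa\sum_{e=(x,x')}\langle\Phi_x,Q_e\Phi_{x'}\rangle ,\qquad\beta,\kappa>0,
\end{equation}
where each plaquette and each edge is counted once. It is invariant under the gauge transformations $Q_e\mapsto g_xQ_eg_{x'}^{-1}$, $\Phi_x\mapsto g_x\Phi_x$. We use the following conventions.
\begin{enumerate}
\item The lattice is $\Lambda=\Z_{L_0}\times\Z_L^{d-1}$, with $L_0\ge L$ even. The coordinate $x_0$ is called time, and $u_t$ is the configuration on the slice $\{x_0=t\}$.
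\item $\E$ is the expectation for the probability measure with density proportional to $e^{\mathcal S}$ relative to the invariant measures on $G$ and $M$. A \emph{Gibbs measure} is a solution of the DLR equations for \eqref{e:action} on $\Z^d$.
\item $\rho$ is a unitary representation of $G$ on a finite-dimensional space $V$. Matrices carry the Hilbert--Schmidt norm $\|\cdot\|$.
\item Unless stated otherwise, $c,C$ are positive constants which do not depend on $\beta,\kappa$ or on any length.
\end{enumerate}
Throughout, $R\ge1$ is an integer, and $y=Re_1$ is the position of a second static charge, the first being at the origin.

\begin{definition}[Wilson loops]
For a loop $\ell$ let $W_\ell=\Tr\rho(Q_\ell)$, where $Q_\ell$ is the ordered product along $\ell$. We write $\ell_x$ for the straight loop which winds once around the time direction through the spatial point $x$, and $\square_R$ for the boundary of a fixed $R\times R$ square in the $(x_0,x_1)$-plane.
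\end{definition}

\begin{definition}[Dressed loops]
A \emph{dressing} is a continuous $\End(V)$-valued function $\Psi$ of the configuration on a slice, with $\|\Psi\|\le1$ and
\begin{equation}\label{e:cov}
\Psi(g\cdot u)=\rho(g_0)\Psi(u)\rho(g_y)^{-1}
\end{equation}
for every gauge transformation $g$. With $\ell_x^T$ the straight path from $(0,x)$ to $(T,x)$, let
\[
W_{\Psi,T}=\Tr\big[\Psi(u_0)^*\rho(Q_{\ell_0^T})\Psi(u_T)\rho(Q_{\ell_y^T})^*\big].
\]
\end{definition}

Thus $W_{\Psi,T}$ is an $R\times T$ rectangular loop whose two spatial sides have been smeared. Our main result is the following.

\begin{theorem}[Perimeter law]\label{theo:main}
Let $d\ge4$, and suppose that $V$ contains a common eigenvector of $\rho(H)$. For every $\eta>0$ there is $\beta_0$ such that the following holds for all $\beta,\kappa\ge\beta_0$.
\begin{enumerate}
\item If $L\ge\max(10R,\log\beta\kappa)$, then $\E\big[W_{\ell_0}\overline{W_{\ell_y}}\big]\ge e^{-\eta L_0}$.
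\item For every $R$ there is a local dressing $\Psi$, independent of $L$ and $L_0$, such that $\E W_{\Psi,T}\ge e^{-\eta T}$ for all $L$ as in (1) and all $1\le T<L_0$.
\item For every $R$ there is a periodic Gibbs measure $\mu_R$ with $\Re\mu_R(W_{\square_R})\ge e^{-\eta R}$. There is also a single Gibbs measure $\mu$ with $|\mu(W_{\square_R})|\ge e^{-\eta R}$ for all large $R$.
\end{enumerate}
\end{theorem}

If $H$ is abelian, the hypothesis holds for every $\rho$. By (1), the static potential
\[
\mathsf V_L(R)=-\lim_{L_0\to\infty}\frac1{L_0}\log\E\big[W_{\ell_0}\overline{W_{\ell_y}}\big]
\]
is at most $\eta$, uniformly in $R$ and $L$. The behavior at strong coupling is the opposite. This is classical \cite{OS78,DF80}, and we include a short proof to show that it is uniform in $\kappa$.

\begin{proposition}[Area law]\label{prop:area}
Suppose that some central element of $G$ fixes $M$ pointwise and acts on $V$ as a scalar $\zeta\ne1$. Let $\beta\le(16dN)^{-1}$, let $\kappa$ be arbitrary, and put $\sigma=-\log(8dN\beta)>0$. For $R\le L/2$, $1\le T<L_0$, every dressing $\Psi$ and every Gibbs measure $\mu$,
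\[
\big|\E\big[W_{\ell_0}\overline{W_{\ell_y}}\big]\big|\le(\dim V)^2e^{-\sigma RL_0},\qquad
|\E W_{\Psi,T}|\le e^{-\sigma RT},\qquad|\mu(W_{\square_R})|\le(\dim V)e^{-\sigma R^2}.
\]
\end{proposition}

\begin{corollary}
Let $d\ge4$, $G=SU(N)$ and $V=\C^N$, and let $M$ be the adjoint orbit of a matrix with at least one simple eigenvalue. For every sufficiently large $\kappa$, the model obeys the area law for small $\beta$ and the perimeter law of Theorem~\ref{theo:main} for all $\beta\ge\beta_0$.
\end{corollary}

Indeed, the center acts trivially on $M$, and $H$ preserves the eigenline of a simple eigenvalue.

Our second result concerns the photon. For a translation invariant measure $\mu$, let $\langle f;g\rangle$ be $\mu(fg)$ minus the Ces\`aro limit of $\mu(fg_x)$ over the translates $g_x$ of $g$. For ergodic $\mu$ this is the covariance. The subtraction ensures that the next theorem cannot hold merely because $\mu$ is a mixture of phases.

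\begin{theorem}[Absence of a mass gap]\label{theo:photon}
Let $d\ge4$, and suppose that $H$ has a character $\chi:H\to U(1)$ with non-zero differential. There are $\beta_0,C_0$ such that the following holds for $\beta\ge\beta_0$ and $\kappa\ge C_0\beta^2$. If $\mu$ is a limit point of the torus measures as $L_0=L\to\infty$, then there are no constants $s>d$ and $C<\infty$ for which
\begin{equation}\label{e:decay}
|\langle f;g\rangle|\le C\,\frac{(1+\operatorname{diam}A+\operatorname{diam}A')^C}{(1+\operatorname{dist}(A,A'))^{s}}\,\|f\|_\infty\|g\|_\infty
\end{equation}
holds for all bounded gauge invariant $f,g$ with finite supports $A,A'$.
\end{theorem}

The exponent $d$ is that of the field strength in free Maxwell theory. The table lists some examples. Theorem~\ref{theo:photon} applies to all of them, and the last three are among the models of \cite{SSZ25}.

\begin{center}
\begin{tabular}{c c c c}
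$G$ & $M$ & $H$ & $\rho$ in Theorem~\ref{theo:main}\\ \hline
$SU(N)$ & regular adjoint orbit & $U(1)^{N-1}$ & any\\
$SU(N)$ & $\C P^{N-1}$ & $U(N-1)$ & defining\\
$SO(3)$ & $\mathbb S^2$ & $SO(2)$ & any\\
$U(2)$ & $\mathbb S^3$ (electroweak) & $U(1)$ & any\\
$U(N)$, $N\ge3$ & $\mathbb S^{2N-1}$ & $U(N-1)$ & determinant
\end{tabular}
\end{center}

\begin{remark}
Parts (1) and (2) of Theorem~\ref{theo:main} hold for the torus measure itself. In part (3) we do not identify $\mu_R$ or $\mu$ with a limit of torus measures. If the periodic Gibbs measure is unique, then it equals $\mu_R$ for every $R$.
\end{remark}

Our main tool is Lemma~\ref{lem:GD}. It says that static charges have bounded energy as soon as there is a dressing which is stable under Gaussian noise of the size of the thermal fluctuations. It is a nonlinear relative of the Gaussian domination of Fr\"ohlich, Simon and Spencer \cite{FSS76}. By the Efron--Stein inequality, stability can be checked one variable at a time, so no information on long-range correlations is needed.

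The dressing is built from known ingredients. We pass to a $U(1)$ field by 't~Hooft's abelian projection \cite{tH81} and attach a Coulomb field to the charges as in \cite{Dir55,FM86}. Monopoles, defined as in \cite{DT80}, are joined by Dirac strings of minimal length. We control these strings by an argument from quantum error correction \cite{DKLP02}. The proof of Theorem~\ref{theo:photon} is of Mermin--Wagner type, and it follows the picture of the photon as a Goldstone boson \cite{GKSW15}.

Section~\ref{sec:measure} contains the general estimates on the measure, and Section~\ref{sec:monopoles} constructs the dressing. Theorems~\ref{theo:main} and~\ref{theo:photon} are proved in Sections~\ref{sec:RP} and~\ref{sec:IBP}. Several questions remain. We expect Theorem~\ref{theo:photon} to hold for all $\beta,\kappa\ge\beta_0$, and we expect the flux to converge to a free Maxwell field. Our method says nothing about large $\beta$ and small $\kappa$, which includes the confinement problem for pure Yang--Mills theory.

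\section{Yang--Mills--Higgs measure}\label{sec:measure}

Up to a constant, $-\mathcal S$ is the energy
\[
\cE=\frac\beta2\sum_p\|Q_p-1\|^2+\frac\kappa2\sum_{e=(x,x')}|\Phi_x-Q_e\Phi_{x'}|^2 .
\]

\subsection{Large fields}

Call a plaquette \emph{$\varepsilon$-large} if $\|Q_p-1\|>\varepsilon$, and an edge \emph{$\varepsilon$-large} if $|\Phi_x-Q_e\Phi_{x'}|>\varepsilon$. The following bound requires no relation between $\beta$ and $\kappa$.

\begin{lemma}\label{lem:large}
Given $\varepsilon,\delta>0$, there is $\beta_0$ such that for $\beta,\kappa\ge\beta_0$ and $L\ge\log\beta\kappa$, any $k$ given plaquettes and edges are all $\varepsilon$-large with probability at most $\delta^k$.
\end{lemma}

\begin{proof}
Let $Z_s=\int e^{-s\cE}$. We first show that $Z_{1/2}\le C^{|\Lambda|}Z_1$. Put
\[
\alpha=\beta^{-\dim H/2}\max(\beta,\kappa)^{-\dim M/2},\qquad\alpha'=\kappa^{-\dim M/2}.
\]
For $U'\in G$, $\varphi,\varphi'\in M$ and $j\ge1$, the set
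\begin{equation}\label{e:set}
\{U\in G:\ \|U-U'\|\le j\beta^{-1/2},\ |\varphi-U\varphi'|\le j\kappa^{-1/2}\}
\end{equation}
has Haar measure at most $Cj^{\dim G}\alpha$. Indeed, $U\mapsto U\varphi'$ maps it into a ball of radius $Cj\max(\beta,\kappa)^{-1/2}$, and it meets each fiber in a set of diameter at most $2j\beta^{-1/2}$. Let $A$ be the set \eqref{e:set} for $U'=1$, $\varphi=\varphi'=\varphi_0$, $j=1$. Using a local section of $G\to M$, we see that $A$ has measure at least $c\alpha$.

By gauge invariance we may set all temporal edges equal to $1$, except those from time $L_0-1$ to time $0$. Let $n=L^{d-1}$. Restrict the remaining edges to $A$ and all $\Phi_x$ to $|\Phi_x-\varphi_0|\le\kappa^{-1/2}$. Then every term of $\cE$ is bounded by $C$, so
\[
Z_1\ge c^{|\Lambda|}(\alpha'\alpha^{d-1})^{|\Lambda|}\alpha^n .
\]
For $Z_{1/2}$, drop the spatial plaquettes, the terms in the slice $t=0$, and the terms between times $L_0-1$ and $0$. Integrate the slices $t=L_0-1,\dots,1$ in this order, first the edges and then the vertices. By \eqref{e:set} each edge gives a factor at most $C\alpha$, and each vertex gives at most $C\alpha'$. Thus $Z_{1/2}\le C^{|\Lambda|}(\alpha'\alpha^{d-1})^{|\Lambda|-n}$. The ratio $Z_{1/2}/Z_1$ is at most $C^{|\Lambda|}(\beta\kappa)^{Cn}$, and $n\log\beta\kappa\le|\Lambda|$. This proves the claim.

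Call a unit $d$-cube large if it contains an $\varepsilon$-large plaquette or edge. If all cubes are large, then $\cE\ge c\varepsilon^2\min(\beta,\kappa)|\Lambda|$. By the claim and Markov's inequality, this event has probability at most $\delta_1^{|\Lambda|}$, where $\delta_1=Ce^{-c\varepsilon^2\min(\beta,\kappa)}$. The measure is reflection positive for coordinate hyperplanes through sites. The chessboard estimate (\cite{FILS78}, \cite[Theorem~5.8]{Bis09}) therefore bounds the probability that $j$ given cubes are large by $\delta_1^j$. The $k$ given objects force at least $ck$ given cubes to be large.
\end{proof}

\subsection{The transfer operator}

Identify a configuration on a slice with the point $u=(\sqrt\beta\,Q_e,\sqrt\kappa\,\Phi_x)$ of the Euclidean space $\mathbb X$ which has one $N\times N$ matrix for each edge and one vector for each vertex. Gauge transformations act orthogonally on $\mathbb X$. If the temporal edges between two consecutive slices $u,u'$ equal $1$, the energy between them is $|u-u'|^2/2$. Let $\cE_0$ be the energy within a slice. The transfer operator $\cT$ has the kernel
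\[
\cT(u,u')=e^{-\cE_0(u)/2}\,e^{-|u-u'|^2/2}\,e^{-\cE_0(u')/2}
\]
on the compact configuration manifold of a slice. We have
\begin{equation}\label{e:mid}
e^{-|u-u'|^2/2}=\int_{\mathbb X}k(u-z)k(u'-z)\,\dif z,\qquad k(z)=\mathrm{const}\cdot e^{-|z|^2}.
\end{equation}
Hence $\cT$ is positive and injective. It is of trace class and commutes with gauge transformations.

Let $\cT_0$ be its restriction to gauge invariant functions, and let $\cT_y$ be its restriction to $\End(V)$-valued functions satisfying \eqref{e:cov}. The projections onto these spaces are averages over gauge transformations, which play the role of the last layer of temporal edges. With $Z=\Tr\cT_0^{L_0}$, this gives
\begin{equation}\label{e:traces}
\E\big[W_{\ell_0}\overline{W_{\ell_y}}\big]=Z^{-1}\Tr\cT_y^{L_0},\qquad
\E W_{\Psi,T}=Z^{-1}\Tr\big(\cT_0^{L_0-T}\Psi^*\cT_y^T\Psi\big).
\end{equation}
Here $\Psi$ acts by multiplication and is a contraction from the first space to the second.

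\begin{lemma}[Gaussian domination for dressings]\label{lem:GD}
Let $\Psi:\mathbb X\to\End(V)$ be measurable, with $\|\Psi\|\le1$, and satisfy \eqref{e:cov} Lebesgue almost everywhere. Let $\xi$ be a standard Gaussian vector in $\mathbb X$, and put
\[
\widehat\Psi(u)=\E_\xi\Psi(u+\xi),\qquad s=\E\|\widehat\Psi(u_0)\|^2 .
\]
Then $\widehat\Psi$ is a dressing, and for $1\le T<L_0$,
\[
\E W_{\widehat\Psi,T}\ge s^{T+1},\qquad\E\big[W_{\ell_0}\overline{W_{\ell_y}}\big]\ge s^{L_0+1}.
\]
\end{lemma}

\begin{proof}
The function $\widehat\Psi$ is smooth, and it satisfies \eqref{e:cov} because the law of $\xi$ is gauge invariant. We may assume $s>0$. For $0\le T\le L_0$ put $g(T)=Z^{-1}\Tr(\cT_0^{L_0-T}\widehat\Psi^*\cT_y^T\widehat\Psi)$. Then $g(0)=s$. The main point is that $g(1)\ge s^2$.

Let $P_0$ be the projection onto gauge invariant functions and $\mathcal R=P_0\cT^{L_0-1}$. This is a positive operator, and its kernel is also pointwise non-negative. So
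\[
Z^{-1}\mathcal R(u',u)\,e^{-\cE_0(u)/2}k(u-z)\,k(u'-z)e^{-\cE_0(u')/2}\,\dif u\,\dif u'\,\dif z
\]
is a probability measure, by \eqref{e:mid}. Under it, $u$ and $u'$ each have the law of a slice. The vector $\xi=2z-u-u'$ is standard Gaussian and independent of $(u,u')$. Since $\mathcal R\ge0$ as an operator, the form
\[
\mathcal B(f,f')=\E\Tr\big[f(u,z)^*f'(u',z)\big]
\]
is positive semi-definite.

Take $f(u,z)=\Psi(2z-u)$ and $f'(u,z)=\widehat\Psi(u)$. Then $\mathcal B(f',f')=g(1)$ and $\mathcal B(f,f)\le1$. Since $2z-u=u'+\xi$,
\[
\mathcal B(f,f')=\E\Tr\big[\Psi(u'+\xi)^*\widehat\Psi(u')\big]=s .
\]
The Cauchy--Schwarz inequality gives $s^2\le g(1)$.

In eigenbases of $\cT_0$ and $\cT_y$, the ratio $g(T)/g(0)$ is the $T$-th moment of a probability measure on $(0,\infty)$. By Jensen's inequality, $g(T)\ge g(0)(g(1)/g(0))^T\ge s^{T+1}$ for $T\ge1$. Finally $g(L_0)\le Z^{-1}\Tr\cT_y^{L_0}$, because $\widehat\Psi$ is a contraction. Now use \eqref{e:traces}.
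\end{proof}

\subsection{Strong coupling}

\begin{proof}[Proof of Proposition~\ref{prop:area}]
Given $(Q,\Phi)$, declare each temporal plaquette open, independently, with probability $1-e^{-\beta(N+\Re\Tr Q_p)}\le2N\beta$. Conditionally on the open set, the closed plaquettes have constant weight. In each layer between two consecutive times, the temporal plaquettes correspond to the spatial edges, so the open ones define a bond percolation. Its clusters are finite.

Suppose that in one of the layers crossed by the observable, its two temporal sides belong to different clusters. Multiply all temporal edges above the first cluster by the central element. This changes neither the open plaquettes nor the Higgs terms, so it preserves the conditional measure. It multiplies the observable by $\zeta^{\pm1}$. The conditional expectation therefore vanishes.

In a given layer, the two sides are connected with probability at most $\sum_{n\ge R}(4dN\beta)^n\le e^{-\sigma R}$. Given $(Q,\Phi)$ the layers are independent, and the three bounds follow.
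\end{proof}

\section{Monopoles on the lattice}\label{sec:monopoles}

In this section we assume the hypotheses of Theorem~\ref{theo:main} and construct a function $\Psi$ for which the quantity $s$ of Lemma~\ref{lem:GD} is close to $1$.

\subsection{Forms}

A $k$-form is a function on oriented $k$-cells which is odd under reversal. We write $\dif$ for the coboundary, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|_1$, $\|\cdot\|_2$ for the $\ell^2$ pairing and the $\ell^1$ and $\ell^2$ norms. On a box, a closed integer form of positive degree is the coboundary of an integer form. We also need a version with compact support.

\begin{lemma}\label{lem:primitive}
Let $\omega$ be a closed integer $k$-form on $\Z^D$ supported in a finite box, where $1\le k<D$. Then $\omega=\dif\omega'$ for an integer form $\omega'$ which is supported within distance $1$ of the box and satisfies $|\omega'|\le D\|\omega\|_1$.
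\end{lemma}

\begin{proof}
On the dual lattice, $\omega$ is a cycle of dimension $D-k\ge1$ in a box. Collapse the box to a corner, one coordinate at a time. Each projection changes the cycle by the boundary of the prism that it sweeps out. It does not increase the $\ell^1$ norm, and the prism has coefficients at most $\|\omega\|_1$. At the end the cycle is zero.
\end{proof}

\subsection{The dressing}\label{sec:dressing}

Let $w\in V$ be a unit eigenvector of $\rho(H)$. The line $\C\rho(g)w$ depends only on $\varphi=g\varphi_0$. This defines a smooth equivariant map from $M$ to the lines in $V$.

Given a point $\tilde u\in\mathbb X$, let $q_e$ be the point of $G$ nearest to $\beta^{-1/2}\tilde u_e$, and let $\varphi_x$ be the point of $M$ nearest to $\kappa^{-1/2}\tilde u_x$. Choose a unit vector $w_x$ in the line of $\varphi_x$, and define the $\R/2\pi\Z$-valued $1$-form
\[
\theta_e=\arg\big(w_x^*\rho(q_e)w_{x'}\big),\qquad e=(x,x').
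\]
This makes sense for almost every $\tilde u$. Nearest points are unique almost everywhere, and the projection onto $G$ pulls null sets back to null sets. Moreover, $q\mapsto w_x^*\rho(q)w_{x'}$ is a non-zero analytic function on the connected group $G$.

Fix an orientation of each plaquette, and let $F_p\in(-\pi,\pi]$ represent $(\dif\theta)_p$. The \emph{monopole form}
\[
m=\dif F/2\pi
\]
is a closed integer $3$-form with $|m|\le3$.

We use only the spatial directions $1,2,3$. In the slice, let $B=[-4R,4R]^3$ and $B_0=[-2R,2R]^3$. Fix weights $c_p\in[1,2]$ on the plaquettes of $B$ which are linearly independent over $\mathbb Q$. Among the integer $2$-forms on $B$ with $\dif\Sigma=m$, let $\Sigma$ minimize $\sum_pc_p|\Sigma_p|$. On the dual lattice, $\Sigma$ is a shortest system of Dirac strings joining the monopoles to each other or to the boundary.

The minimizer is unique. Two minimizers have equal absolute values on every plaquette, by the choice of the weights. Their average is then an admissible integer form, and it has smaller cost unless they coincide.

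The form $F-2\pi\Sigma$ is closed and equals $\dif\theta$ modulo $2\pi$. Hence there is a real $1$-form $a$ on $B$ with
\begin{equation}\label{e:lift}
a\equiv\theta\pmod{2\pi},\qquad\dif a=F-2\pi\Sigma .
\end{equation}
It is unique up to $2\pi$ times the coboundary of an integer function. Let $J$ be a unit flow from $0$ to $y$ in $B_0$ with $\|J\|_2\le C$. Such a flow exists because effective resistances in three-dimensional cubes are uniformly bounded \cite[Proposition~2.15]{LP16}. Define
\begin{equation}\label{e:Psi}
\Psi(\tilde u)=e^{i\langle a,J\rangle}\,w_0w_y^* .
\end{equation}
For any function $\lambda$ we have $\langle\dif\lambda,J\rangle=\lambda_y-\lambda_0$. Therefore $\Psi$ depends neither on the choice of $a$ nor on the phases of the $w_x$. A gauge transformation replaces $w_x$ by $\rho(g_x)w_x$ and leaves $\theta$ unchanged. So $\Psi$ satisfies \eqref{e:cov}, and $\|\Psi\|=1$.

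\subsection{Bad vertices}

The function $\Psi$ depends on one slice. To show that the monopoles in this slice come in nearby groups, we use their world lines in the four-dimensional torus $\Lambda'\subset\Lambda$ spanned by $e_0,\dots,e_3$.

Attach two independent standard Gaussian vectors $\xi_i,\xi_i'$ to each edge and each vertex $i$ of $\Lambda'$. For any choice of one of the two at each $i$, adding the noise to $(\sqrt\beta\,Q,\sqrt\kappa\,\Phi)$ defines $\theta,F,m$ on all of $\Lambda'$ as above. Call the noise at an edge $\varepsilon$-large if one of its two vectors has norm greater than $\varepsilon\sqrt\beta$, and likewise at a vertex with $\varepsilon\sqrt\kappa$. A vertex is \emph{bad} if there is an $\varepsilon$-large plaquette, edge or noise within $\ell^\infty$-distance $2$ of it, and \emph{good} otherwise. A \emph{cluster} is a connected component of the set of bad vertices.

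Near a good vertex, for every choice of the noise,
\[
\rho(q_e)w_{x'}=e^{i\theta_e}w_x+O(\varepsilon),\qquad q_p=1+O(\varepsilon),
\]
and hence $|F_p|\le C\varepsilon$. We take $\varepsilon$ so small that $C\varepsilon\le\pi/8$. Then a $3$-cube with $m\ne0$ has only bad vertices. Two such cubes in a common $4$-cell belong to the same cluster. So the restriction $m_K$ of $m$ to the cubes of a cluster $K$ is closed.

Let $\delta>0$. If $\beta,\kappa$ are large, depending on $\varepsilon$ and $\delta$, then
\begin{equation}\label{e:Peierls}
\P(\text{all vertices of }A\text{ are bad})\le\delta^{|A|}\qquad\text{for every set }A.
\end{equation}
Indeed, the event forces one of at most $C^{|A|}$ families, each of at least $c|A|$ distinct objects, to be $\varepsilon$-large. We then use Lemma~\ref{lem:large} and the independence of the noise. There are at most $C^n$ connected sets of $n$ vertices through a given point. Thus, for each fixed $C_1$, and with $C$ depending on $C_1$,
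\begin{equation}\label{e:animal}
\P\big(\text{some connected }A\ni x\text{ with }|A|\le C_1n\text{ has at least $n$ bad vertices}\big)\le(C\delta)^n .
\end{equation}

\subsection{Stability under noise}

\begin{proposition}\label{prop:stable}
For $\Psi$ as in \eqref{e:Psi}, we have $\E\|\widehat\Psi(u_0)\|^2\to1$ as $\min(\beta,\kappa)\to\infty$, uniformly in $R$ and in $L_0\ge L\ge\max(10R,\log\beta\kappa)$.
\end{proposition}

\begin{proof}
Write $\Psi$ for $\Psi(u_0+\xi)$, and $\Psi^{(i)}$ for the same quantity with $\xi_i$ replaced by $\xi_i'$. The Efron--Stein inequality \cite[Theorem~3.1]{BLM13}, applied given $u_0$ to the real and imaginary parts of each entry, gives
\begin{equation}\label{e:ES}
1-\E\|\widehat\Psi(u_0)\|^2\le\frac12\sum_i\E\|\Psi-\Psi^{(i)}\|^2,
\end{equation}
where $i$ runs over the edges and vertices of $B$. Fix $i$, and let $x$ be $i$ itself or an endpoint of $i$. Primes denote the objects defined with $\xi_i'$. We have $\theta'=\theta+\gamma$, where $\gamma$ is supported on the edges at $x$ and $|\gamma|\le\pi$. In particular, $m=m'$ on the cubes which do not contain $x$.

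\medskip
\textbf{Good vertices.} Suppose that $x$ is good. Choose the phase of $w_x'$ so that $|w_x'-w_x|\le C\varepsilon$. Then $|\gamma|\le C\varepsilon$ and $F'=F+\dif\gamma$. Hence $m'=m$ and $\Sigma'=\Sigma$, and we may take $a'=a+\gamma$. This gives
\begin{equation}\label{e:good}
\|\Psi-\Psi^{(i)}\|\le C\varepsilon\Big(\1_{x\in\{0,y\}}+\sum_{e\ni x}|J_e|\Big).
\end{equation}

\medskip
\textbf{Comparison strings.} Suppose now that $x$ is bad. Let $\mathcal N$ be the event that some cluster meeting $B$ has at least $R$ vertices. By \eqref{e:animal}, $\P(\mathcal N)\le CR^3(C\delta)^R$. We work on the complement of $\mathcal N$.

For a cluster $K$ meeting $B$, let $\bar K$ be its projection onto the slice $x_0=0$. For a plaquette $p$ in this slice, set
\[
\Gamma_K(p)=\pm\sum_{t=0}^{R-1}m_K\big(p\times[t,t+1]\big).
\]
The form $m_K$ is closed and vanishes at time $R$. So, for the appropriate sign, $\dif\Gamma_K=m_K$ on the slice. The form $\Gamma_K$ is supported on plaquettes with vertices in $\bar K$, and $\|\Gamma_K\|_1\le C|K|$. The restriction $\Gamma$ of $\sum_K\Gamma_K$ to $B$ therefore satisfies $\dif\Gamma=m$. Define $\Gamma'$ in the same way from $m'$.

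\medskip
\textbf{Locality of the minimal strings.} Let $D$ be the union of the sets $\bar K$ and of the vertices of the plaquettes on which $\Sigma$ or $\Sigma'$ is non-zero. Let $\cC$ be the connected component of $x$ in $D$, and write $\1_\cC$ for the indicator of the plaquettes with vertices in $\cC$.

Any two faces of a cube have a common vertex or adjacent vertices. So the faces of a cube which carry any of $\Sigma,\Sigma',\Gamma,\Gamma'$ all lie in one component of $D$. If the cube contains $x$, this component is $\cC$. Consequently
\[
\dif\big(\Sigma\1_\cC+\Sigma'\1_{\cC^c}\big)=m,\qquad
\dif\big(\Sigma'\1_\cC+\Sigma\1_{\cC^c}\big)=m',\qquad
\dif\big(\Gamma\1_\cC+\Sigma\1_{\cC^c}\big)=m .
\]
By the first two identities and minimality, $\Sigma\1_{\cC^c}$ and $\Sigma'\1_{\cC^c}$ have the same cost. By uniqueness they are equal. By the third identity and its primed version,
\[
\|\Sigma\1_\cC\|_1+\|\Sigma'\1_\cC\|_1\le2\|\Gamma\1_\cC\|_1+2\|\Gamma'\1_\cC\|_1\le Cn,\qquad
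n:=\sum_{K:\,\bar K\subset\cC}|K|\ge1 .
\]
Thus $|\cC|\le Cn$. The union of $\cC$ and the clusters counted in $n$ is connected, contains $x$, has at most $Cn$ vertices, and has at least $n$ bad ones. By \eqref{e:animal},
\begin{equation}\label{e:tail}
\P(x\text{ bad},\ \mathcal N^c,\ n=k)\le(C\delta)^k .
\end{equation}

\medskip
\textbf{The change of phase.} Write $a'=a+\gamma+2\pi b$, where $b$ is an integer $1$-form on $B$. By \eqref{e:lift},
\[
\dif b=(F'-F-\dif\gamma)/2\pi-(\Sigma'-\Sigma).
\]
Hence $\|\dif b\|_1\le Cn$, and $\dif b$ is supported at distance at least $2$ from the boundary of the cube $B_{x,n}$ with center $x$ and radius $C_2n$, for a suitable constant $C_2$.

Suppose that $C_2n\le R$. If $B_{x,n}$ does not meet $B_0$, then $b$ is exact on $B_0$, and $\langle b,J\rangle\in\Z$. Otherwise $B_{x,n}\subset B$. By Lemma~\ref{lem:primitive} we can then change $b$ by an exact integer form so that it is supported in $B_{x,n}$ and $|b|\le Cn$. This changes $\langle b,J\rangle$ by an integer. In both cases,
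\begin{equation}\label{e:bad}
\|\Psi-\Psi^{(i)}\|\le2\cdot\1_{x\in\{0,y\}}+Cn\sum_{e\subset B_{x,n}}|J_e| .
\end{equation}

\medskip
\textbf{Summation.} On $\mathcal N$, and when $C_2n>R$, we use $\|\Psi-\Psi^{(i)}\|\le2$. Insert \eqref{e:good}, \eqref{e:tail} and \eqref{e:bad} into \eqref{e:ES}, and apply Cauchy--Schwarz in $B_{x,n}$. For small $\delta$ we obtain
\[
1-\E\|\widehat\Psi(u_0)\|^2\le C\Big(\varepsilon^2+\sum_{k\ge1}k^8(C\delta)^k\Big)\big(1+\|J\|_2^2\big)+CR^6(C\delta)^{\max(1,cR)} .
\]
The right side is at most $C(\varepsilon^2+\delta)$, uniformly in $R$. Both $\varepsilon$ and $\delta$ can be taken arbitrarily small.
\end{proof}

\section{Proof via reflection positivity}\label{sec:RP}

\subsection{Winding loops and dressed loops}

\begin{proof}[Proof of Theorem~\ref{theo:main} (1), (2)]
By Proposition~\ref{prop:stable}, we can choose $\beta_0$ so that $s\ge s_0:=e^{-\eta/120}$ in Lemma~\ref{lem:GD}. Both bounds follow from that lemma. The dressing $\widehat\Psi$ depends only on the variables in $B$, and its definition does not involve $L$ or $L_0$.
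\end{proof}

\subsection{Square loops}

To remove the dressing, we cut off a corner by reflecting in diagonal hyperplanes. The torus $\Lambda$ is not reflection positive for these. However, the Cauchy--Schwarz inequality that we need survives for the functional
\[
\omega(f)=\sup\{\mu(f):\ \mu\text{ a periodic Gibbs measure}\}.
\]
It is translation invariant. For matrices we write $(A,A')=\Re\Tr(A^*A')$.

\begin{lemma}\label{lem:diag}
Let $\vartheta$ be the reflection in a hyperplane $x_0\pm x_1=j$, $j\in\Z$, acting on configurations and hence on functions. Let $A_-$ and $A_+$ be continuous local matrix-valued functions which depend on the two opposite closed half-spaces. Then
\[
\omega\big((A_-,A_+)\big)\le\omega\big((A_-,\vartheta A_-)\big)^{1/2}\,\omega\big((\vartheta A_+,A_+)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be a periodic Gibbs measure. Let $\mathcal L$ be the lattice generated by $l(e_0\pm e_1)$ and $le_2,\dots,le_{d-1}$. We choose $l$ so that $\mu$ is $\mathcal L$-invariant and $l$ is much larger than the distance of the supports of $A_\pm$ from a fixed point of the hyperplane. We work on the torus $\Z^d/n\mathcal L$, with $n$ even. The $\mathcal L$-translates of the hyperplane cut it into $n$ slabs.

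Every edge and plaquette lies in one slab, except for the plaquettes in the directions $(0,1)$ which are bisected by a hyperplane. Such a plaquette has weight $\exp(\beta(U_-,U_+))$, where $U_\pm$ are the products along its two halves. Expanding the exponential, we write this weight as the inner product of a function of $U_-$ with the same function of $U_+$. For small $t>0$, the positive factor $1+t(A_-,A_+)$ is likewise the inner product of $1\oplus\sqrt tA_-$ and $1\oplus\sqrt tA_+$.

Insert this factor at all $\mathcal L$-translates. The resulting partition function is $\Tr\mathcal K^n$. Here the Hilbert--Schmidt operator $\mathcal K$ integrates out one slab. It acts on functions of the variables in a hyperplane, with values in the tensor product of the inner product spaces just introduced. The mirror image of the slab gives $\mathcal K^*$. By H\"older's inequality for traces,
\[
\Tr\mathcal K^n\le\Tr(\mathcal K\mathcal K^*)^{n/2}.
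\]
The right side is the partition function in which the hyperplanes carry alternately the factors $1+t(A_-,\vartheta A_-)$ and $1+t(\vartheta A_+,A_+)$.

Take logarithms, divide by the volume, and let $n\to\infty$. We obtain an inequality between two pressures which agree at $t=0$. The pressure is Lipschitz in the interaction, so $\log(1+tf)$ may be replaced by $tf$ up to $O(t^2)$. For a continuous finite-range interaction, the right derivative of the pressure along a periodic local perturbation is the maximum of the mean of that perturbation over the Gibbs measures with the same period \cite[Chapters~15, 16]{Geo11}. Comparing right derivatives gives
\[
2\mu\big((A_-,A_+)\big)\le\omega\big((A_-,\vartheta A_-)\big)+\omega\big((\vartheta A_+,A_+)\big).
\]
Taking $A_+=0$ or $A_-=0$ shows that both terms on the right are non-negative. Now replace $A_\pm$ by $\lambda^{\pm1}A_\pm$ and optimize over $\lambda>0$.
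\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main} (3)]
Take $T=12R$, and translate the dressed loop in time so that its dressings lie at $x_0=\pm6R$. They occupy the region $|x_1|\le4R$. Call the real part of this observable $O_0$. A limit point of the torus measures is a translation invariant Gibbs measure, so $\omega(O_0)\ge s_0^{T+1}$ by Lemma~\ref{lem:GD}.

We give points by their coordinates $(x_0,x_1)$. The hyperplane $x_0+x_1=0$ separates the two dressings, and it cuts the temporal sides at $(0,0)$ and $(-R,R)$. Thus $O_0=(A_-,A_+)$, where each $A_\pm$ is a dressing multiplied on both sides by unitary matrices. In particular $\|A_\pm\|\le1$. By Lemma~\ref{lem:diag}, the observable $O_1=(A_-,\vartheta A_-)$ satisfies $\omega(O_1)\ge s_0^{2(T+1)}$.

The observable $O_1$ is an L-shaped dressed loop, with outer corner $(0,0)$ and inner corner $(-R,R)$. Its inner side and its two dressings lie in $x_0-x_1\le-2R$. The hyperplane $x_0-x_1=-R$ therefore cuts off only the path $\ell$ from $(-R,0)$ through $(0,0)$ to $(0,R)$. So $O_1=(A',\rho(Q_\ell))$, where $A'$ depends on the other half-space and $\|A'\|\le1$. The path $\ell$ and its mirror image form a square of side $R$. A second application of Lemma~\ref{lem:diag} gives
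\[
\omega(\Re W_{\square_R})\ge s_0^{4(T+1)}\ge s_0^{52R}>e^{-\eta R/2}.
\]
This yields a periodic Gibbs measure $\mu_R$ with $\Re\mu_R(W_{\square_R})\ge e^{-\eta R/2}$.

For the last assertion, let $b_1,b_2,\dots$ be independent and uniform on $[1,2]$, and put $\nu=\sum_kb_kk^{-2}\mu_k$. The number $\Re\nu(W_{\square_R})$ is affine in $b_R$, with slope at least $R^{-2}e^{-\eta R/2}$. So its modulus is less than $R^{-4}e^{-\eta R/2}$ with probability at most $2R^{-2}$. By the Borel--Cantelli lemma, the normalization $\mu$ of $\nu$ almost surely has the required property.
\end{proof}

\section{Proof via integration by parts}\label{sec:IBP}

We now prove Theorem~\ref{theo:photon}. We show that the law of the unbroken $U(1)$ field is insensitive to slowly varying shifts. We then show that under \eqref{e:decay} such shifts could be detected.

The local marginals of the torus measures have uniformly bounded densities. So convergence to $\mu$ holds for all bounded measurable local functions, and the bound of Lemma~\ref{lem:large} holds for $\mu$.

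\subsection{The unbroken field}

Choose $g_x$ with $g_x\varphi_0=\Phi_x$, uniformly and independently, and put $U_e=g_x^{-1}Q_eg_{x'}$. On the torus, the field $U$ has density proportional to
\[
\exp\Big(\mathcal S_1(U)-\frac\kappa2\sum_e|U_e\varphi_0-\varphi_0|^2\Big),\qquad\mathcal S_1(U)=\beta\sum_p\Re\Tr U_p .
\]
For $U\in G$, let $h(U)$ be the nearest point of $H$ in the bi-invariant metric. It is unique for almost every $U$, and $h(aUb)=a\,h(U)\,b$ for $a,b\in H$. Write $U=hk$. Under Haar measure on $G$, the factors $h$ and $k$ are independent, and $h$ is Haar distributed on $H$.

The Higgs term depends only on $k$. Let $\nu_\kappa$ be the law of $k$ tilted by this term. We have $\|k-1\|\le\operatorname{dist}(U,H)\le C|U\varphi_0-\varphi_0|$, and $U\varphi_0$ is uniform on $M$ under Haar measure. Hence $\sqrt\kappa\,\|k-1\|$ has Gaussian tails under $\nu_\kappa$, uniformly in $\kappa\ge1$.

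The differential of $\chi$ is invariant under $\operatorname{Ad}(H)$. So there is an element $X$ of the Lie algebra of $H$ which commutes with $H$ and satisfies $\chi(e^{tX})=e^{it}$. In this section we put $\theta_e=\arg\chi(h_e)$ on positively oriented edges. Then $\dif\theta$ is a gauge invariant function of $(Q,\Phi)$.

\begin{lemma}\label{lem:shift}
Let $\beta\ge1$ and $\kappa\ge C_0\beta^2$, with $C_0$ large. For every finitely supported real $1$-form $v$, the laws of $\theta$ and $\theta+v$ under $\mu$ are at total variation distance at most $C_\beta\|\nabla v\|_2$. Here $\nabla$ is the lattice gradient of the components of $v$.
\end{lemma}

\begin{proof}
We first work on the torus. Given $h$ and all other $k_{e'}$, the law of $k_e$ is $\nu_\kappa$ tilted by a factor $e^{f}$ with $|f|\le C\beta\|k_e-1\|$. It is therefore within $C\beta/\sqrt\kappa$ of $\nu_\kappa$ in total variation. For large $C_0$, the conditional law of $k$ given $h$ satisfies Dobrushin's condition with constant at most $1/2$. Hence, uniformly in $h$ and the volume, bounded local functions have exponentially decaying conditional covariances (\cite{Gro79}, \cite[Section~8.2]{Geo11}).

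The marginal density of $h$ is proportional to $e^{S(h)}$, where $S(h)=\log\int e^{\mathcal S_1(hk)}\prod_e\nu_\kappa(\dif k_e)$. Let $\partial_e$ be the derivative along $h_e\mapsto e^{tX}h_e$. Integration by parts gives
\[
I_{ee'}:=\E[\partial_eS\,\partial_{e'}S]=-\E[\partial_e\partial_{e'}S]
=-\E\big[\partial_e\partial_{e'}\mathcal S_1+\operatorname{Cov}(\partial_e\mathcal S_1,\partial_{e'}\mathcal S_1\mid h)\big].
\]
So $|I_{ee'}|\le C_\beta e^{-c\operatorname{dist}(e,e')}$. The kernel $I$ is translation invariant and positive semi-definite. It annihilates exact forms, because $S$ is invariant under the gauge transformations $g_x=e^{\lambda_xX}$.

Along a subsequence, $I$ converges to a kernel on $\Z^d$ with the same properties. Its Fourier transform $\hat I(\mathbf k)$ is a smooth positive semi-definite matrix which annihilates the symbol of the gradient. Letting $\mathbf k\to0$ along each axis gives $\hat I(0)=0$. Positivity then gives $\|\hat I(\mathbf k)\|\le C_\beta|\mathbf k|^2$. Thus $\langle v,Iv\rangle\le C_\beta\|\nabla v\|_2^2$ for the limiting kernel.

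On the torus, the shift $h_e\mapsto e^{v_eX}h_e$ replaces $\theta$ by $\theta+v$. It changes the density of $h$ in $L^1$ by at most $\E|\sum_ev_e\partial_eS|\le\langle v,Iv\rangle^{1/2}$. Pass to the limit on local events.
\end{proof}

\subsection{The closed flux}

Let $\tau_p$ be independent and uniform on $[\pi/2,3\pi/2]$, and independent of the fields. Let $F_p\in(\tau_p-2\pi,\tau_p]$ represent $(\dif\theta)_p$, and put $m=\dif F/2\pi$. Now call a vertex bad if there is an $\varepsilon$-large plaquette or edge within distance $2$ of it. Then \eqref{e:Peierls} and \eqref{e:animal} hold for $\mu$. Near a good vertex, $\|h_e-U_e\|\le C\varepsilon$, so $|F_p|\le\pi/8$ for small $\varepsilon$. As before, the cubes with $m\ne0$ have only bad vertices, and all clusters are finite.

Split the set of vertices of these cubes into connected components $K$. Each restriction $m_K$ is closed. Since $3<d$, Lemma~\ref{lem:primitive} gives an integer form $\Sigma_K$ with $\dif\Sigma_K=m_K$. We choose it by a translation covariant rule which depends only on $m_K$. Then
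\[
\widetilde F=F-2\pi\sum_K\Sigma_K
\]
is a stationary closed $2$-form, and it is a function of $(\dif\theta,\tau)$.

\begin{lemma}\label{lem:flat}
Let $\delta$ be small and assume \eqref{e:decay}. Then the kernel $\mathsf C(p,q)=\langle\widetilde F_p;\widetilde F_q\rangle$ is summable in $q$, and its Fourier transform vanishes at $0$.
\end{lemma}

\begin{proof}
Write $\widetilde F=\sum_{n\ge0}F^{(n)}$, where $F^{(0)}=F$ and $F^{(n)}$ collects the components with $n$ vertices. The variable $F^{(n)}_p$ depends on the fields within distance $C(n+1)$ of $p$, and it is bounded by $C(n+1)^C$. By \eqref{e:animal}, it is non-zero with probability at most $C(n+1)^d(C\delta)^n$.

When the two supports are disjoint, we can average over $\tau$ and apply \eqref{e:decay}. Together with Cauchy--Schwarz, this gives
\[
|\langle F^{(n)}_p;F^{(n')}_q\rangle|\le C'(n+n'+1)^{C'}\min\big\{(1+\operatorname{dist}(p,q))^{-s},\,(C\delta)^{(n+n')/2}\big\},
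\]
where $C'$ depends on the constants in \eqref{e:decay}. A suitable geometric mean of the two bounds is summable in $n,n'$ and $q$, because $s>d$.

So the Fourier transform $\hat{\mathsf C}(\mathbf k)$ is continuous. Since $\widetilde F$ is closed, the wedge product with the symbol of $\dif$ annihilates the range of $\hat{\mathsf C}(\mathbf k)$. Letting $\mathbf k\to0$ along each axis, we find that every $2$-form in the range of $\hat{\mathsf C}(0)$ has zero wedge product with all of $e_0,\dots,e_{d-1}$. In dimension at least $3$, such a form is zero.
\end{proof}

\begin{lemma}\label{lem:response}
Let $v$ be finitely supported, with $|\dif v|\le\pi/8$. For small $\delta$,
\[
\E\big|\langle\widetilde F(\theta+v)-\widetilde F(\theta)-\dif v,\ \dif v\rangle\big|\le C\delta\|\dif v\|_2^2 ,
\]
where $C$ does not depend on $\beta$, $\kappa$ or $v$.
\end{lemma}

\begin{proof}
Say that $p$ jumps if $F_p(\theta+v)\ne F_p(\theta)+(\dif v)_p$. Given the fields, this has probability at most $|(\dif v)_p|/\pi$, by the choice of $\tau_p$. A plaquette which jumps has only bad vertices. So does a cube carrying a monopole of $\theta+v$.

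A cluster without jumps contributes nothing to $\widetilde F(\theta+v)-\widetilde F(\theta)-\dif v$. A cluster with $n$ vertices which contains a jump at $p$ contributes a form bounded by $Cn$ and supported within distance $Cn$ of $p$. By \eqref{e:animal}, the expectation is at most
\[
C\sum_{n\ge1}n(C\delta)^n\sum_{\operatorname{dist}(p,q)\le Cn}|(\dif v)_p|\,|(\dif v)_q|\le C\sum_{n\ge1}n^{d+1}(C\delta)^n\,\|\dif v\|_2^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:photon}]
Fix $\delta$ so small that the constant $C\delta$ in Lemma~\ref{lem:response} is at most $1/100$, and choose $\beta_0$ accordingly. Suppose that \eqref{e:decay} holds.

Fix a smooth compactly supported $1$-form $v^0$ on $\R^d$ which is not closed. Let $v$ be the lattice $1$-form with components $r^{1-d/2}v^0_j(x/r)$. As $r\to\infty$, the norms $\|\nabla v\|_2$ and $\|\dif v\|_2$ converge to their positive continuum values, and $\sup|\dif v|\to0$. Multiplying $v^0$ by a small constant, we may assume that the distance in Lemma~\ref{lem:shift} is at most $1/2$ for large $r$. Put
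\[
Y(\theta)=\|\dif v\|_2^{-2}\langle\widetilde F(\theta),\dif v\rangle .
\]
Each component of $\dif v$ has sum zero, so the Ces\`aro terms drop out of $\E Y^2$. Thus $\E Y^2=\|\dif v\|_2^{-4}\langle\dif v,\mathsf C\,\dif v\rangle$. The Fourier transform of $\dif v$ concentrates at $0$ as $r\to\infty$. By Lemma~\ref{lem:flat}, $\E Y(\theta)^2\to0$.

On the other hand, $\E|Y(\theta+v)-Y(\theta)-1|\le1/100$ by Lemma~\ref{lem:response}. For large $r$ we therefore have
\[
\P\big(Y(\theta)>1/4\big)\le1/10,\qquad\P\big(Y(\theta+v)>1/4\big)\ge9/10 .
\]
Since $\tau$ is independent of $\theta$, the laws of $\theta$ and $\theta+v$ are at total variation distance at least $4/5$. This contradicts Lemma~\ref{lem:shift}.
\end{proof}

\end{document}
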